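\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bu}{\mathbf u}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\DD}{\mathbb D}
\newcommand{\cB}{\mathcal B}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Reconnection and non-uniqueness for regular patches of the generalized SQG equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $k$ and every sufficiently small $\beta>0$, we construct a patch with $C^k$ boundary on the torus whose evolution under the unforced inviscid generalized surface quasi-geostrophic equation is not unique. The patch consists of two disjoint topological discs. They collide in finite time, at the self-similar rate, and become exactly the stationary Bahouri--Chemin checkerboard. The solution may rest there for any length of time. It may then become regular again, either as two discs or as a single connected patch. In particular, uniqueness fails among patch solutions that conserve energy and are regular at all times but one, and such solutions can change topology.
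\end{abstract}

\section{Introduction}\label{sec:intro}

We study the generalized surface quasi-geostrophic equation (gSQG) on $\T^2=\R^2/(2\mathbb Z)^2$,
\begin{equation}\label{gsqg}
\theta_t+\bu\cdot\nabla\theta=0,\qquad \bu=-\nabla^\perp(-\Delta)^{-1+\frac\beta2}\theta,
\end{equation}
where $\nabla^\perp=(-\partial_2,\partial_1)$ and the mean of $\theta$ does not contribute to $\bu$. The values $\beta=0$ and $\beta=1$ give the 2D Euler and SQG equations. We take $0<\beta<1$. The stream function then has the kernel $c_\beta|x|^{-\beta}$, with $c_\beta>0$, and bounded scalars have continuous velocities. Our subject is patches, that is, solutions $\theta=\one_{D(t)}$.

An Euler patch has a unique evolution, which preserves both its topology and the regularity of its boundary \cite{Yu,Ch,BC}. For $\beta>0$, regular patches exist locally in time \cite{Ro,Ga,GP,KYZ} and are unique while they stay regular \cite{CCG,KYZ,Lu}. Boundaries cannot collide while retaining their regularity \cite{GS,JZ1}. The computations in \cite{CFMR} show two patches colliding and forming corners in a self-similar way; see also \cite{SD}. Motivated by this evidence, Bronzi, Guimar\~aes and Mondaini \cite{BGM} restricted the exponents and profiles of locally self-similar blowup for Sobolev solutions.

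Patch singularities were constructed for small $\beta$ on the half-plane in \cite{KRYZ,GP}, and for patches that touch initially in \cite{JZ2}. For $\beta\in(\frac74,2)$, G\'omez-Serrano and Pasquariello \cite{GSP} found unbounded self-similar fronts that form a corner of small slope. By a symmetry of the equation, such a corner can also be smoothed out instantaneously. Non-uniqueness, on the other hand, is known for very rough solutions of SQG \cite{BSV} and for equations with a singular force \cite{Vi,CFMS,MS}.

Here we ask what a singularity does to the evolution. Does a regular initial patch still determine the solution afterwards? Can colliding patches merge into one regular patch? For small $\beta$ we show that the answer to the first question is no and the answer to the second is yes. There is no force and no wall, and the energy is finite. We know of no earlier example of either phenomenon for gSQG. The singular state is the checkerboard
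\[
\cB=\{x:\ \sin\pi x_1\,\sin\pi x_2>0\}
\]
of Bahouri and Chemin \cite{BaCh}. It is stationary, since its stream function is odd across $\partial\cB$. We construct a regular patch that leaves $\cB$ instantaneously. The symmetries of \eqref{gsqg} then give a regular patch that reaches $\cB$ in finite time, and a second way of leaving it.

Two ideas come from earlier work. The first is that the velocity near a vertex of $\cB$ is dominated by a linear strain accumulated over many scales \cite{BaCh,KS,KRYZ}; see \cite{De} for Euler patches merging in this geometry under an added strain. The second is that an instability present at all small scales produces non-uniqueness \cite{JS,Vi}. The instability used here is described at the start of Section~\ref{sec:proofs}. What matters is that we can follow it nonlinearly while keeping the boundary regular, because only then does time reversal yield regular initial data.

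Section~\ref{sec:main} states the results and Section~\ref{sec:proofs} proves them. Three lemmas used there are established in Section~\ref{sec:aux}.

\section{Statements of the main results}\label{sec:main}

A \emph{patch solution} is a distributional solution $\one_{D(t)}$ of \eqref{gsqg} that is continuous in time with values in $L^1(\T^2)$. It is \emph{$C^k$-regular} on a set of times if, at those times, $\partial D(t)$ is a finite union of disjoint simple closed $C^k$ curves depending continuously on $t$ in $C^k$. Its energy is $\|\theta\|_{\dot H^{-1+\beta/2}}^2$.

We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, where $C$ may depend on $k$ but not on $\beta$. We write $A\sim B$ if $A\lesssim B\lesssim A$.

\begin{theorem}\label{thm:1}
For every $k\ge3$ there is $\beta_k>0$ such that the following holds for $0<\beta<\beta_k$. There are $T>0$ and patch solutions $\theta_{i,t_0}$ on $[-T,T]$, indexed by $i\in\{1,2\}$ and $t_0\in[0,T]$, such that:
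\begin{enumerate}
\item[(i)] They all coincide on $[-T,0)$. There they are $C^k$-regular, and the patch consists of two topological discs with disjoint closures.
\item[(ii)] As $t\uparrow0$, the distance between the discs and the reciprocal of their maximal curvature are comparable to $|t|^{1/\beta}$, with constants depending on $\beta$.
\item[(iii)] $\theta_{i,t_0}(t)=\one_{\cB}$ for $0\le t\le t_0$.
\item[(iv)] $\theta_{i,t_0}$ is $C^k$-regular on $(t_0,T]$. At these times the patch consists of two discs with disjoint closures if $i=1$, and it is connected if $i=2$.
\item[(v)] They all conserve area and energy.
\end{enumerate}
\end{theorem}

Thus one regular patch has a continuum of evolutions. The solutions $\theta_{1,0}$ and $\theta_{2,0}$ are regular except at $t=0$. In the first the discs rebound, and in the second they merge. Reversing time in the second gives a connected regular patch that splits in two. Theorem~\ref{thm:1} is a consequence of the following construction.

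\begin{theorem}\label{thm:2}
For $k\ge3$ and $0<\beta<\beta_k$ there are $T>0$, a patch solution $\one_{D(t)}$ on $[0,T]$ with constant area and energy, and a continuous function $r$ with
\begin{equation}\label{rate}
r(t)^\beta=\sqrt2\,c_\beta\,\beta^{3/2}\,t\,\big(1+O(\beta^{1/3})\big),
\end{equation}
such that:
\begin{enumerate}
\item[(i)] $D(0)=\cB$. On $(0,T]$ the solution is $C^k$-regular, and $D(t)$ consists of two topological discs.
\item[(ii)] The distance between the discs is $\sim r(t)$, and their maximal curvature is $\sim1/r(t)$.
\item[(iii)] On each fixed bounded set, $r(t)^{-1}\partial D(t)$ is $O(\beta^{1/100})$-close in $C^k$ to the hyperbola $x_1x_2=1$.
\end{enumerate}
\end{theorem}

\begin{remark}
The length scale $|t|^{1/\beta}$ is the self-similar scale at constant amplitude. In the notation of \cite{BGM} it corresponds to $\alpha=\beta-1$, the upper endpoint of the range left open there for non-decaying profiles. Our solutions are discontinuous, so the results of \cite{BGM} do not apply to them. We do not prove convergence to an exact self-similar profile. The method needs $\beta$ small in terms of $k$, so it gives neither $C^\infty$ boundaries nor the case $\beta=1$.
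\end{remark}

\section{Proofs}\label{sec:proofs}

We begin with the mechanism. Near the origin, the velocity of $\cB$ is close to a multiple of $|x|^{-\beta}(x_1,-x_2)$. Round off the corners of the two squares that meet there, and write the new boundary as $x_1x_2=A$. To leading order, $A$ is carried in along the vertical axis and out along the horizontal one.

The area $M$ removed within a given distance of the origin acts as a vortex of negative sign. It turns the incoming boundary into the patch, and this increases $M$. In suitable variables,
\[
M_{\tau\tau}=M_{XX}+VM,\qquad M|_{X=0}=0,
\]
with a positive potential $V$. The fastest growing mode has rate about $\sqrt{2\beta}$, in units of the strain at the scale $r$ of the rounded corner. Since $A\approx r^2$ at the corner, this gives $\dot r\approx Cr^{1-\beta}$, which has a nonzero solution starting from $r=0$.

The spectral gap below the leading growth rate is of order $\beta^{5/6}$, whereas the neglected terms act at rate $\beta$. The solution therefore follows the leading mode. We prove this for a regularized equation, uniformly in the initial value of $r$, and then pass to the limit.

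\subsection{The approximating solutions}

Rescale time so that $c_\beta=1$. Fix $m=k+1$ and set
\[
\eps=\beta^{1/2},\qquad L=\beta^{-2/3},\qquad \gamma=L^{-2}=\beta^{4/3},\qquad \eta=\beta^{1/100}.
\]
Let $\chi$ be a smooth even cutoff with $0\le\chi\le1$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$.

For $\nu>0$ replace the kernel $|x|^{-\beta}$ by $G_\nu(x)=(|x|^2+\nu^2)^{-\beta/2}$. For a bounded even function $\theta$ on $\R^2$, put
\begin{equation}\label{psi}
\psi(x)=\frac12\int_{\R^2}\big(G_\nu(x-z)+G_\nu(x+z)-2G_\nu(z)\big)\theta(z)\,dz,\qquad \bu=-\nabla^\perp\psi .
\end{equation}
If $\theta$ is periodic, then $\psi$ is the periodic stream function up to a constant, since both are even and have the same Hessian. The periodized kernel is smooth. Hence the regularized equation has a unique global solution, transported by a smooth flow, and it conserves area and the regularized energy.

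We consider patches invariant under the translations by $(1,\pm1)$ and the rotation $(x_1,x_2)\mapsto(x_2,1-x_1)$. These symmetries are preserved and imply evenness. The patch is then determined by one closed curve near the boundary of $[0,1]^2$.

\medskip\noindent\emph{Coordinates.} Put $y=x_1-x_2$. Given a scale $r>0$, we write the arc $|y|\le0.9$ of this curve near the origin as $x=rZ(s)$, where
\begin{equation}\label{chart}
Z=(S+\sinh s,\ S-\sinh s),\qquad S=\sqrt{\sinh^2s+a(s)} .
\end{equation}
Thus $y=2r\sinh s$ and $x_1x_2=r^2a$. Rotated copies of the arc $|y|\le0.6$ cover the whole curve. We extend $a$ to $\R$ by multiplying it by a fixed cutoff in $y$, equal to $1$ for $|y|\le0.8$ and supported in $|y|\le0.9$. Primes denote $s$-derivatives. Define
\[
\rho=\cosh s,\quad q=\rho^{-\beta},\quad X=\int_0^s\frac{d\sigma}{q(\sigma)},\quad V=2\beta q^2,\quad w=1+\frac{\eps|s|}{10(1+\gamma s^2)} .
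\]
Direct computation gives $1/q\le1+\beta|X|$ and
\begin{equation}\label{w}
|w'|\le\frac\eps{10},\qquad w\lesssim\min\{\beta^{-1/6},1+|s|\},\qquad \int_\R qw^2\,ds\lesssim\frac1\beta,\qquad \beta q\int_0^{|s|}w\lesssim1 .
\end{equation}

Let $-\omega^2$ be the lowest Dirichlet eigenvalue of $-\partial_X^2-V$ on $(0,\infty)$. Let $\varphi$ be its eigenfunction, normalized by $\varphi_X(0)=2$ and extended oddly. Lemma~\ref{lem:spec} gives $\omega=\sqrt{2\beta}\,(1+O(\beta^{1/3}))$. The model profile
\[
\bar a=\frac{\varphi_X-\omega\varphi}{2q}
\]
satisfies $\bar a(0)=1$ and $q\bar a'+\omega\bar a=-\beta q\varphi+\beta q\tanh s\,\bar a$. This equation and the decay in Lemma~\ref{lem:spec} give
\begin{equation}\label{abar}
|\bar a|\lesssim w,\qquad |\partial_s^j\bar a|\lesssim\eps w\quad(1\le j\le m+1).
\end{equation}

The rescaled area between the curve and the axes, and its approximate flux, are
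\begin{equation}\label{MJ}
M(s)=\int_{-s}^s2\rho\,(S-|\sinh\sigma|)\,d\sigma=\int_{-s}^s\frac{2\rho\,a}{S+|\sinh\sigma|}\,d\sigma,\qquad J(s)=q\,\big(a(-s)-a(s)\big).
\end{equation}
Set $R=M-\varphi$ and $Y=J-\omega M$. Let $X_1$ be the value of $X$ at $y=0.65$, so that $X_1\sim r^{-\beta}/\beta$ for small $r$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2((0,X_1),dX)$, and
\[
Q(f,g)=\int_0^{X_1}\!\big(f_Xg_X+(\omega^2-V)fg\big)\,dX,\qquad
\tn{f}^2=\int_0^{X_1}\!\big(f_X^2+(|\omega^2-V|+\gamma)f^2\big)\,dX,
\]
with $Q(f)=Q(f,f)$. Let $n_0=\int_0^\infty\varphi^2dX\sim\beta^{-2}$. The scale $r$ and the rescaled time $\tau$ are determined by the ordinary differential equations
\begin{equation}\label{mod}
\frac{d\tau}{dt}=2r^{-\beta},\qquad \frac{d\log r}{d\tau}=\kappa:=\frac\omega2(1+b),\qquad 1+b:=\frac{\langle\omega M+J,\varphi\rangle}{2\omega n_0},
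\end{equation}
with $r(0)=\nu$ and $\tau(0)=0$.

We choose constants in the following order: a constant $K=K(m)$, then $\beta$ small, and then $r_*=r_*(\beta)$ small. We only consider times at which $r\le r_*$. A quantity is \emph{negligible} if it tends to $0$ as $r_*\to0$, uniformly in $\nu$. It may then be assumed smaller than any fixed power of $\beta$.

\medskip\noindent\emph{Initial data.} We take $a=\bar a-\mu\eps\chi(\eps s)$, multiplied by a cutoff in $y$ that equals $1$ near $0$ and is supported in $|y|\le0.4$. The number $\mu$ is chosen so that $M=0$ at $y=0.4$.

Such a $\mu=O(1)$ exists by the intermediate value theorem. Indeed, $\int_{-s}^s\bar a=\varphi$ is negligible at $y\sim1$, and the last integrand in \eqref{MJ} is $a+O(e^{-|\sigma|})$. Up to negligible errors in the norms below, $R=O(1)$ for $s\le1/\eps$, $R=O(e^{-s})$ afterwards, and $Y=-\omega R$. Consequently
\begin{equation}\label{data}
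|a-\bar a|\lesssim\eps,\quad |\partial_s^ja|\lesssim\eps w\ \ (1\le j\le m),\quad |b|\lesssim\beta,\quad \tn{R}+\|Y\|\lesssim1\qquad\text{at }t=0.
\end{equation}

\begin{proposition}\label{prop}
There is $K=K(m)$ such that, for small $\beta$ and $\nu<r_*$, the representation \eqref{chart} persists while $r\le r_*$. Moreover, on $|y|\le0.6$ and for every unit interval $I\ni s$ in that region,
\begin{equation}\label{boot}
|a-\bar a|\le\eta w,\qquad \|a'\|_{H^{m-1}(I)}\le K\eps w(s),\qquad |b|\le\tfrac12,\qquad \tn{R}\le\beta^{-1/5}.
\end{equation}
In fact $|b|\lesssim\eps$.
\end{proposition}

These bounds hold strictly at $t=0$. By continuity, it suffices to assume them on a time interval and to improve them. We make this assumption in the next two subsections.

\subsection{The reduced equations}

The arcs $0.6\le|y|\le0.9$ are rotated copies of arcs with $|y|\approx0.1$ to $0.4$. The change of chart is smooth and preserves the condition $x_1x_2=0$. Hence \eqref{boot} implies, on all of $\R$,
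\begin{equation}\label{hyp}
|a-1|\lesssim\eta(1+|s|),\qquad \|a\|_{H^m(s-1,s+1)}\lesssim w(s).
\end{equation}
It also implies $|\partial_s^j(S/\rho-1)|\lesssim\eta e^{-|s|}$ for $0\le j\le m-1$. The constants are independent of $K$, because $K\eps\le\eta$.

By \eqref{mod}, $r$ increases and $(r^\beta)_t=\beta\omega(1+b)$. So the elapsed time $t$ is negligible. The velocity is bounded uniformly in $\nu$, so the displacement of a particle is negligible as well.

\medskip\noindent\emph{Reduction to the plane.} Let $\theta^\flat$ be the indicator of the two planar regions that lie beyond the curves $\pm rZ(\R)$, in the directions $\pm(1,1)$. It agrees with $\theta$ on $(-\frac34,\frac34)^2$. The stream function of $\theta-\theta^\flat$ is therefore smooth near the arc $|y|\le0.7$. It has two parts.
\begin{itemize}
\item The first is generated by $\one_\cB-\one_{\{x_1x_2>0\}}$. It is odd in each variable, so it equals $x_1x_2$ times a function with bounded derivatives.
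\item The second is even. It is generated by regions of area $O_\beta(r^2\log\frac1r)$ per unit square, and its derivatives obey the same bound.
\end{itemize}
In the equations below, these two parts add $O(r^{3\beta/4})$ to the transport coefficient, the source and the flux, and to their $s$-derivatives in the norms used. For the transport coefficient we use that the velocity is odd.

\medskip\noindent\emph{The equation for $a$.} The time derivative at fixed $y$ is $\DD=\partial_\tau-\kappa\tanh s\,\partial_s$. Write the curve as $x_1x_2=A(y,t)$. Then $A_t+(u_1-u_2)A_y=x_2u_1+x_1u_2$, which in the rescaled variables reads
\begin{equation}\label{aeq}
\DD a+2\kappa a+ca'=N .
\end{equation}
The planar parts of $c$ and $N$ are estimated in Lemma~\ref{lem:vel}, applied with the regularization parameter $\nu/r\le1$. Put $\tilde c=c-\kappa\tanh s$ and $f_j=\partial_s^ja$. On $|y|\le0.7$ we obtain
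\begin{gather}
a_\tau+\tilde c\,a'+2\kappa a=-\beta qM+O(\beta w),\label{a0}\\
|c-q|+|\tilde c'|\lesssim\beta+\eta e^{-|s|},\label{c}\\
\partial_\tau f_j+\tilde cf_j'+2\kappa f_j=\int\Gamma(s,\sigma)f_j'(\sigma)\,d\sigma+O(\eta e^{-|s|})\sum_{i=1}^m|f_i|+P_j\quad(1\le j\le m).\label{aj}
\end{gather}
Here the $L^2$ norm of $P_j$ on a unit interval around $s$ is $O(\beta w(s))$. The middle term on the right of \eqref{aj} comes from derivatives of $S/\rho$ and of $\kappa\tanh s$. None of the constants depends on $K$.

The characteristics $d\xi/d\tau=\tilde c(\xi)$ are particle paths, and $|\tilde c|\le2$. A characteristic that ends in $|y|\le0.6$ has always been in $|y|\le0.65$. Since $\tilde c\ge\frac14$ on $|s|\le1/\beta$, each characteristic crosses this interval at most once.

\medskip\noindent\emph{The equations for $M$ and $J$.} Incompressibility gives the exact identity
\[
\partial_t(r^2M)\big|_y=\psi(rZ(-s))-\psi(rZ(s)).
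\]
By Lemma~\ref{lem:flux},
\begin{equation}\label{M}
\DD M+2\kappa M=J+E_1,\qquad |E_1|\lesssim\beta qw+r^{3\beta/4},\qquad E_1|_{s=0}=0.
\end{equation}
For $s\ge0$, \eqref{MJ} gives $M_X=q(a(s)+a(-s))+e$ with $|e|+|e_X|\lesssim e^{-s}$. Now subtract \eqref{a0} at $s$ from \eqref{a0} at $-s$ and multiply by $q$. Using \eqref{c} and $\DD q=O(\eps\beta q)$, we get
\begin{equation}\label{J}
\DD J+2\kappa J=M_{XX}+VM-e_X+E_2,\qquad |E_2|\lesssim\beta qw+\eps e^{-s}.
\end{equation}
By \eqref{w} and \eqref{boot},
\begin{equation}\label{E}
\|E_1\|+\|E_2\|\lesssim\eps,\qquad \|J\|\lesssim\beta^{-1/2},\qquad \|M\|\lesssim\beta^{-1}.
\end{equation}

The endpoint $X_1$ is fixed in the variable $y$. Hence, with $\lambda=\kappa(\operatorname{sech}^2s+\beta\tanh^2s)$,
\begin{equation}\label{drift}
\frac d{d\tau}\int_0^{X_1}g\,dX=\int_0^{X_1}(\DD g-\lambda g)\,dX,\qquad \DD\partial_X=\partial_X\DD+\lambda\partial_X .
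\end{equation}
At $X_1$, the quantities $J$, $M_X$, $E_1$, $\varphi$ and $\varphi_X$ are negligible, while $M$ is bounded in terms of $\beta$ by \eqref{boot}. All boundary terms at $X_1$ below are therefore negligible.

Finally, $\DD\varphi=-\kappa q^{-1}\tanh s\,\varphi_X$, and Lemma~\ref{lem:spec} gives
\begin{equation}\label{phi}
\|\varphi\|\lesssim\beta^{-1},\qquad \tn{\varphi}\lesssim\beta^{-1/3},\qquad \|\varphi_{XX}\|\lesssim\beta^{1/3},\qquad \|\DD\varphi\|\lesssim\beta^{1/6}.
\end{equation}

\subsection{Proof of Proposition~\ref{prop}}

\noindent\textbf{Step 1: the amplitude.} By \eqref{M} and \eqref{J},
\[
\DD(\omega M+J)=-\omega b\,(\omega M+J)+M_{XX}+(V-\omega^2)M-e_X+\omega E_1+E_2 .
\]
Pair this with $\varphi$. The terms $M_{XX}+(V-\omega^2)M$ give only a boundary term at $X_1$, because $M(0)=\varphi(0)=0$. By \eqref{E}--\eqref{phi}, the errors and the drift terms contribute $O(\beta^{-1/2})$. Since $\omega n_0\sim\beta^{-3/2}$,
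\[
b_\tau=-\omega b(1+b)+O(\beta).
\]
Hence $|b|\lesssim\eps$, and $2\kappa=\omega+O(\beta)$.

\medskip\noindent\textbf{Step 2: derivatives.} Let $\xi(\tau)$ be a characteristic ending in $|y|\le0.6$. Let $\zeta(y)$ be a cutoff equal to $1$ on $|y|\le0.65$ and supported in $|y|\le0.7$. Set
\[
W=(1+(s-\xi)^2)^{-2},\qquad \mathcal N=\sum_{j=1}^m\int f_j^2\,W\zeta^2\,ds,\qquad p=\frac1{1+|\xi|}.
\]
We differentiate $\mathcal N$ using \eqref{aj} and estimate the terms in turn.
\begin{itemize}
\item By \eqref{c}, $|\tilde c(s)-\tilde c(\xi)|\lesssim(\beta+\eta p)(1+|s-\xi|)$. Therefore $|(\partial_\tau+\tilde c\partial_s)W|\lesssim(\beta+\eta p)W$.
\item The derivative of $\zeta$ along the flow is $c\,\partial_s\zeta$, which is negligible.
\item By \eqref{skew}, the term containing $\Gamma$ contributes $O(\beta\mathcal N)$. The error from the region $\zeta\neq1$ is negligible, since $q\lesssim r^\beta$ there.
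\item By \eqref{boot}, the terms with the factor $\eta e^{-|s|}$ contribute $O(\eta K^2\eps^2p)$. This includes the corresponding part of $\tilde c'$; its remaining part contributes $O(\beta\mathcal N)$.
\item The terms $P_j$ contribute $O(\beta w(\xi)\mathcal N^{1/2})$.
\end{itemize}
The damping rate is $4\kappa=(2\sqrt2+o(1))\eps$, while $|\frac d{d\tau}\log w(\xi)|\le\eps/5$. By Young's inequality, $\widetilde{\mathcal N}=\mathcal N/w(\xi)^2$ satisfies
\[
\widetilde{\mathcal N}_\tau\le(-\eps+C\eta p)\widetilde{\mathcal N}+C\eps^3+C\eta K^2\eps^2p .
\]
We have $p\le\beta$ when $|\xi|\ge1/\beta$, and $\int p\,d\tau\lesssim\log\frac1\beta$ over the remaining times. For small $\beta$ we have $\eta K^2\log\frac1\beta\le1$. Gr\"onwall's inequality and \eqref{data} then give $\mathcal N\le C\eps^2w(\xi)^2$, with $C$ independent of $K$.

We now fix $K$ large enough that this improves the second bound in \eqref{boot}. From here on, constants may depend on $K$.

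\medskip\noindent\textbf{Step 3: the spectral gap.} Equations \eqref{M} and \eqref{J} become
\[
\DD R=Y+f,\qquad \DD Y+2\omega Y=R_{XX}-(\omega^2-V)R-e_X+g,
\]
where $f=E_1-\omega bM-\DD\varphi$ and $g=E_2-\omega E_1-\omega bY$. By \eqref{E}, \eqref{phi} and Step 1, we have $\|f\|\lesssim1$ and $\|g\|\lesssim\eps$.

We also have $R(0)=Y(0)=0$, together with the pointwise bounds
\[
|R_X|\lesssim1+s,\qquad |R|\lesssim s(1+s),\qquad |Y|\lesssim\eps s(1+s).
\]
So $\langle Y,e_X\rangle=O(\eps)$, and the terms involving $\kappa\operatorname{sech}^2s$ are $O(\eps)$. Moreover $|\DD V|\lesssim\eps\beta^2$ and $\|R\|\le L\tn{R}$. Using \eqref{drift},
\begin{equation}\label{en1}
\frac12\frac d{d\tau}\big(\|Y\|^2+Q(R)\big)=-2\omega\|Y\|^2+\langle Y,g\rangle+Q(R,f)+O\big(\eps+\beta\|Y\|^2+\beta\tn{R}^2\big).
\end{equation}

We estimate the three parts of $Q(R,f)$. First, \eqref{boot} gives $|M_{XX}|\lesssim\eps q^2w+e^{-s}$ on $y\le0.6$. The remaining interval contributes negligibly. Integrating by parts and using \eqref{w},
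\[
|Q(R,E_1)|\lesssim\int_0^{X_1}|R_{XX}E_1|\,dX+\eps\tn{R}\,\|E_1\|+\eps\lesssim\eps+\beta\tn{R}.
\]
Second, \eqref{phi} gives
\[
|\omega b\,Q(R,M)|\lesssim\beta^{2/3}\tn{R}+\beta\tn{R}^2 .
\]
Third, $-\partial_X\DD\varphi=\lambda\varphi_X+\kappa q^{-1}\tanh s\,\varphi_{XX}$, and Lemma~\ref{lem:spec} gives
\[
|Q(R,\DD\varphi)|\lesssim\eps+\beta^{5/6}\tn{R}.
\]

To obtain damping of $R$, we use the further identity
\begin{equation}\label{en2}
\frac d{d\tau}\big(\langle R,Y\rangle+\omega\|R\|^2\big)=\|Y\|^2-Q(R)+\langle f,Y+2\omega R\rangle+\langle R,g-e_X\rangle-\langle\lambda R,Y+\omega R\rangle,
\end{equation}
valid up to a negligible boundary term. Let $\delta=\beta^{5/6}$, so that $\delta\omega\sim\gamma$. After multiplication by $\delta$, the last three terms in \eqref{en2} are
\[
O\big(\eps+\delta\|Y\|^2+\beta^{2/3}\tn{R}+\beta\tn{R}^2\big).
\]

By the definition of $b$, we have $\langle R,\varphi\rangle=bn_0-\langle Y,\varphi\rangle/(2\omega)$ up to a negligible error. Hence $\gamma\langle R,\varphi\rangle^2/n_0\lesssim\beta^{1/3}(1+\|Y\|^2)$. The coercivity estimate \eqref{coer} gives a constant $c_0>0$ such that
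\begin{equation}\label{co2}
Q(R)\ge c_0\tn{R}^2-C\beta^{1/3}(1+\|Y\|^2).
\end{equation}
Define
\[
\mathcal E=\|Y\|^2+Q(R)+\delta\big(\langle R,Y\rangle+\omega\|R\|^2\big).
\]
Since $\delta\ll\omega$, \eqref{co2} shows that
\[
\mathcal E\le C(\|Y\|^2+\tn{R}^2),\qquad \|Y\|^2+\tn{R}^2\le C(\mathcal E+1).
\]
Combine \eqref{en1}--\eqref{co2} with $|\langle Y,g\rangle|\le\omega\|Y\|^2+C\eps$. For some $c_1,c_2>0$,
\[
\mathcal E_\tau\le-c_1\delta\big(\|Y\|^2+\tn{R}^2\big)+C\eps+C\beta^{2/3}\tn{R}\le-c_2\delta\,\mathcal E+C\eps .
\]
Here we used $\beta\ll\delta$ and $\beta^{4/3}/\delta=\eps$. With \eqref{data}, this gives $\mathcal E\le C\eps/\delta=C\beta^{-1/3}$. Therefore
\begin{equation}\label{R}
\tn{R}\lesssim\beta^{-1/6},
\end{equation}
which improves the last bound in \eqref{boot}.

\medskip\noindent\textbf{Step 4: the pointwise bound.} We claim that
\begin{equation}\label{Rpt}
\eps|R|\lesssim\beta^{1/48}w\qquad\text{on }[0,X_1].
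\end{equation}
Recall that $X\sim s$ for $s\le1/\beta$. There are three ranges.
\begin{itemize}
\item For $X\le L$, we have $|R|\le X^{1/2}\tn{R}$. By \eqref{R}, $\eps|R|\lesssim\beta^{1/12}(\eps X)^{1/2}\lesssim\beta^{1/12}w$.
\item For $L\le X\le\beta^{-3/4}$, we have $R^2\le2\|R\|\|R_X\|\lesssim L\tn{R}^2$. So $\eps|R|\lesssim1$, while $w\gtrsim\beta^{-1/12}$.
\item For $X\ge\beta^{-3/4}$, Lemma~\ref{lem:spec} gives $\omega^2-V\gtrsim\beta^{5/4}$. Sobolev's inequality on this interval yields $R^2\lesssim\beta^{-5/8}\tn{R}^2$, so $\eps|R|\lesssim\beta^{1/48}$.
\end{itemize}
This proves \eqref{Rpt}.

Subtract the equation for $\bar a$ from \eqref{a0}, and use \eqref{abar}, \eqref{c} and Step 1. We find
\[
(\partial_\tau+\tilde c\partial_s+2\kappa)(a-\bar a)=-\beta qR+O(\beta w+\eps e^{-|s|})=O\big(\eps\beta^{1/48}w+\eps e^{-|s|}\big).
\]
Now integrate along a characteristic. We have $2\kappa\ge\eps$, and $\log w$ varies at rate at most $\eps/5$. Also, $e^{-|s|}$ has bounded integral during the crossing of $|s|\le1/\beta$ and is at most $\beta$ elsewhere. Hence $|a-\bar a|\lesssim\beta^{1/48}w$, and this is less than $\eta w/2$ for small $\beta$.

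All the bounds in \eqref{boot} are now improved. They also keep $S$ and $a'$ under control, so the chart persists. \qed

\subsection{Proof of Theorem~\ref{thm:2}}

By \eqref{mod} and Proposition~\ref{prop}, the solution with parameter $\nu$ has
\[
r_\nu(t)^\beta=\nu^\beta+\beta\omega t\,(1+O(\eps)).
\]
So the proposition applies on an interval $[0,T]$ independent of small $\nu$. Along a sequence $\nu\to0$, the functions $r_\nu$ converge uniformly to a function $r$. It satisfies \eqref{rate} once the original unit of time is restored.

On each interval $[t_1,T]$ with $t_1>0$, the arcs \eqref{chart} are bounded in $H^m$ and are equi-Lipschitz in time, in the sup norm at fixed $y$. A further subsequence therefore converges in $C([t_1,T];C^{m-1})$ for every $t_1>0$. The limit satisfies \eqref{hyp} and the first two bounds in \eqref{boot}. It bounds a patch $D(t)$, which consists of a rounded square and its translate by $(1,1)$.

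By \eqref{w}, the symmetric difference between the approximate patch and $\cB$ has area $O_\beta(r_\nu^2\log\frac1{r_\nu})$. Hence the approximate solutions converge in $C([0,T];L^p)$ for every $p<\infty$, and $D(0)=\cB$.

Since $\beta<1$, the gradients of the periodized kernels converge in some $L^{p'}$ with $p'>1$. So the velocities converge uniformly, and $\one_{D(t)}$ solves \eqref{gsqg}. Conservation of area and energy passes to the limit. This proves (i), because $m-1=k$.

For bounded $s$ we have $a=1+O(\eta)$ in $C^k$, which is (iii). The two arcs near the origin satisfy $x_1+x_2=\pm2rS$, where $S\ge1-O(\eta)$ everywhere and $S(0)=1+O(\eta)$. Their distance is therefore $\sim r$. Finally, $|Z'|\sim\rho$ and $|Z''|\lesssim\rho$, so the curvature is $O(1/r)$. At $s=0$ it equals $(1+O(\eta))/(\sqrt2\,r)$. This proves (ii). \qed

\subsection{Proof of Theorem~\ref{thm:1}}

A reflection reverses the sign of the Biot--Savart law. Therefore, if $\theta$ solves \eqref{gsqg}, so do
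\[
\theta(x_2,x_1,-t)\qquad\text{and}\qquad1-\theta(x_1,-x_2,t).
\]
Both transformations fix $\one_\cB$. Let $\Theta_1=\one_{D(t)}$ be the solution of Theorem~\ref{thm:2}, and let $\Theta_2(x,t)=1-\Theta_1(x_1,-x_2,t)$. For $t>0$, the patch of $\Theta_2$ is the complement in $\T^2$ of two disjoint closed discs, so it is connected. Define
\[
\theta_{i,t_0}(x,t)=
\begin{cases}
\Theta_1(x_2,x_1,-t),&-T\le t\le0,\\
\one_\cB(x),&0\le t\le t_0,\\
\Theta_i(x,t-t_0),&t_0\le t\le T.
\end{cases}
\]
Each piece solves \eqref{gsqg}, and the pieces match continuously in $L^p$ for every $p<\infty$. Hence $\theta_{i,t_0}$ is a patch solution on $[-T,T]$. Statements (i)--(v) follow from Theorem~\ref{thm:2}. \qed

\section{Auxiliary Results}\label{sec:aux}

The first lemma describes the leading mode and the spectral gap.

\begin{lemma}\label{lem:spec}
For small $\beta$, the operator $-\partial_X^2-V$ on $(0,\infty)$ with the Dirichlet condition has a lowest eigenvalue $-\omega^2$, and $\omega^2=2\beta+O(\gamma)$. Its eigenfunction with $\varphi_X(0)=2$ satisfies
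\[
|\varphi|\lesssim Xe^{-X/L},\qquad |\varphi_X|\lesssim e^{-X/L},\qquad n_0=\int_0^\infty\varphi^2\,dX\sim L^3 .
\]
We have $-C\gamma\le\omega^2-V\le C\gamma(1+X/L)$, and $\omega^2-V\gtrsim\beta^{5/4}$ for $X\ge\beta^{-3/4}$. If $X_1\ge1/\beta$ and $f\in H^1(0,X_1)$ vanishes at $0$, then
\begin{equation}\label{coer}
\tn{f}^2\le C\,Q(f)+C\gamma\,\langle f,\varphi\rangle^2/n_0 .
\end{equation}
\end{lemma}

\begin{proof}
Put $X=Lz$. Then $L^2(-\partial_X^2+2\beta-V)=-\partial_z^2+U_\beta(z)$, where $U_\beta=2\beta L^2(1-q^2)$. Since $\beta^2L^3=1$, we have $U_\beta\to4z$ locally uniformly. Moreover $0\le U_\beta\lesssim z$, and $U_\beta\gtrsim\min\{z,\beta^{-1/3}\}$ for $z\ge1/L$.

Consequently, any $L^2$-normalized sequence with bounded quadratic form, along $\beta\to0$, is precompact in $L^2$. The form is lower semicontinuous along such sequences. Compactly supported test functions give the matching upper bound. So the lowest eigenvalue $\mu_\beta$ tends to the lowest eigenvalue $\mu_0$ of the Airy operator $-\partial_z^2+4z$, which is simple. The normalized ground states converge in $L^2$ and, by the equation, locally in $C^1$. The limit has nonzero derivative at $0$.

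Beyond a fixed value of $z$ we have $U_\beta-\mu_\beta\ge9$. By comparison, the ground states are $O(e^{-3z})$. Integrating the equation from infinity shows that their derivatives are $O(e^{-2z})$. Since $\omega^2-V=\gamma(U_\beta-\mu_\beta)$, this proves everything except \eqref{coer}.

We next show that $\gamma\|f\|^2\le CQ(f)+C\gamma\langle f,\varphi\rangle^2/n_0$. Suppose this fails. Then there are $\beta_n\to0$ and $L^2$-normalized functions $f_n(z)$, on intervals exhausting $(0,\infty)$, such that
\[
\int\big((\partial_zf_n)^2+(U_{\beta_n}-\mu_{\beta_n})f_n^2\big)\,dz+n\Big(\int f_n\hat\varphi_n\,dz\Big)^2\le\frac1n ,
\]
where $\hat\varphi_n$ is the normalized ground state. By the compactness above, a subsequence converges to a unit vector. This vector is orthogonal to the Airy ground state and has Airy form at most $\mu_0$, which is impossible.

Finally, $\omega^2-V\ge-C\gamma$ gives $\tn{f}^2\le Q(f)+C\gamma\|f\|^2$. This proves \eqref{coer}.
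\end{proof}

The remaining two lemmas concern the planar configuration bounded by $\pm Z(\R)$, in rescaled variables. In both, $a\in C_c^\infty(\R)$ satisfies \eqref{hyp}, $G=G_\nu$ with $0<\nu\le1$, and $\psi,\bu$ are given by \eqref{psi}. The constants do not depend on $\nu$. The coefficients in \eqref{aeq} are
\[
c=\frac{u_1-u_2}{4\rho},\qquad N=\frac{x_2u_1+x_1u_2}2,\qquad\text{evaluated at }x=Z(s).
\]

\begin{lemma}\label{lem:vel}
We have $c=qS/\rho+c_*$ with $|c_*|+|c_*'|\lesssim\beta$, and $N=-\beta qM+O(\beta w)$. For $1\le j\le m$,
\begin{equation}\label{diff}
\partial_s^j(N-c_*a')=-c_*f_j'+\int\Gamma(s,\sigma)f_j'(\sigma)\,d\sigma+P_j,\qquad \|P_j\|_{L^2(s-1,s+1)}\lesssim\beta w(s).
\end{equation}
The kernel $\Gamma$ is supported in $|s-\sigma|\le1$. For every $C^1$ weight $\mathcal W\ge0$ and every $f\in C_c^\infty(\R)$,
\begin{equation}\label{skew}
\Big|\iint\mathcal W(s)\Gamma(s,\sigma)f(s)f'(\sigma)\,d\sigma\,ds\Big|\lesssim\beta\int qf^2\sup_{|\sigma-s|\le1}\big(\mathcal W(\sigma)+|\mathcal W'(\sigma)|\big)\,ds .
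\end{equation}
\end{lemma}

\begin{proof}
Let $x=Z(s)$ and $z=Z(\sigma)$. A tilde denotes evaluation at $\sigma$. Green's formula gives $\bu(x)=\int H\,Z'(\sigma)\,d\sigma$, where
\[
H=G(x-z)-G(x+z)=(x\cdot z)H_0,\qquad H_0=\beta\int_{-1}^1\big(|x|^2+|z|^2+\nu^2-2t\,x\cdot z\big)^{-1-\beta/2}dt .
\]
We have $x\cdot z=2\Pi$ with $\Pi=S\tilde S+\sinh s\sinh\sigma$. The key identity is
\[
\Pi\,(S\sinh\sigma-\tilde S\sinh s)=a\tilde S\sinh\sigma-\tilde aS\sinh s .
\]
Together with $S'=(\rho\sinh s+a'/2)/S$, it gives
\begin{equation}\label{cN}
c=\int H_0\Pi\,\frac{\tilde\rho}\rho\,d\sigma,\qquad
N=\int H_0\Big[\Pi\,\frac S{\tilde S}\,\tilde a'+\frac{2\tilde\rho}{\tilde S}\big(a\tilde S\sinh\sigma-\tilde aS\sinh s\big)\Big]d\sigma .
\end{equation}
Thus every term of $N$ has an explicit factor $a$, $\tilde a$ or $\tilde a'$.

By \eqref{hyp}, we have $S\sim\rho$, $|x+z|\gtrsim\rho+\tilde\rho$, and $|x-z|\gtrsim(\rho+\tilde\rho)\min\{1,|s-\sigma|\}$. Write $O^*(g)$ for a quantity whose $s$-derivatives of orders $0,\dots,m$ are $O(g)$, allowing an extra factor $1+|f_m(s)|/w(s)$ at order $m$. Put $\vartheta=\tilde\rho/\rho$. We split the integrals with a smooth partition of unity into three regions: an outer one where $\vartheta\ge10$, an inner one where $\vartheta\le\frac1{10}$, and a middle one where $\vartheta\sim1$.

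\smallskip\noindent\emph{Outer region.} Here $H_0=2\beta(2\tilde\rho)^{-2-\beta}(1+O^*(1/\vartheta))$. The integrands of $c$ and $N$ are, respectively,
\[
\frac\beta2(2\tilde\rho)^{-\beta}\,\frac{S+\sgn\sigma\sinh s}\rho+O^*\Big(\frac{\beta q}\vartheta\Big),\qquad
\beta a\,(2\tilde\rho)^{-\beta}\sgn\sigma+O^*\Big(\frac{\beta q(w+\tilde w)}\vartheta\Big).
\]
The terms that are odd in $\sigma$ cancel. This region therefore contributes $qS/\rho+O^*(\beta q)$ to $c$ and $O^*(\beta qw)$ to $N$.

\smallskip\noindent\emph{Inner region.} Here $H_0=2\beta(2\rho)^{-2-\beta}(1+O^*(\vartheta))$. The integrand of $c$ is $O^*(\beta q\vartheta^2)$. That of $N$ is
\[
\frac\beta2(2\rho)^{-\beta}\Big(1+\sgn s\,\frac{\sinh\sigma}{\tilde S}\Big)\tilde a'-\beta(2\rho)^{-\beta}\sgn s\,\frac{\tilde\rho}{\tilde S}\,\tilde a+O^*\big(\beta q(w+\tilde w)\vartheta\big).
\]
The first parenthesis equals $2\cdot\one_{\{s\sigma>0\}}+O(e^{-|\sigma|})$. After an integration by parts, the first term contributes $O^*(\beta qw)$.

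By \eqref{MJ} and the last bound in \eqref{w}, the second term contributes $-\beta qM+O(\beta w)$. The $s$-derivatives of this contribution are $O(\beta w)$. Indeed, each derivative falls either on the cutoff, which localizes $\sigma$ near $\pm s$, or on $(2\rho)^{-\beta}$, which produces a factor $\beta$.

\smallskip\noindent\emph{Middle region.} This region has bounded length. Away from the diagonal we have $H_0=O^*(\beta q\rho^{-2})$. So the part with the cutoff $1-\chi(s-\sigma)$ contributes $O^*(\beta q)$ to $c$ and $O^*(\beta qw)$ to $N$. All the contributions considered so far are consistent with \eqref{diff}, by the Leibniz rule.

It remains to treat the part with the cutoff $\chi(s-\sigma)$. Set $\sigma=s+h$ and differentiate in $s$ at fixed $h$. Here $\Pi\sim\rho^2$, and
\[
G(x-z)=\rho^{-\beta}\big(h^2\Lambda+\nu^2\rho^{-2}\big)^{-\beta/2},\qquad \Lambda=\rho^{-2}\Big|\int_0^1Z'(s+th)\,dt\Big|^2\sim1 .
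\]
Also, $\rho^\beta G(x+z)$ is the power $-\beta/2$ of a quantity comparable to $1$. It follows that
\begin{equation}\label{H}
|H|+|\partial_sH|\lesssim\beta q|h|^{-1/4},\qquad |\partial_hH|\lesssim\beta q|h|^{-5/4}.
\end{equation}
This part therefore contributes $c_{\rm n}$ to $c$, with $|c_{\rm n}|+|c_{\rm n}'|\lesssim\beta q$, and it contributes $O(\beta qw)$ to $N$.

For higher derivatives we keep $N$ and $ca'$ together. Their difference contains $\int\chi(h)HB\,dh$, where
\[
B=\frac12\Big(\frac S{\tilde S}\,\tilde a'-\frac{\tilde\rho}\rho\,a'\Big)+\frac{\tilde\rho}{\tilde S\,\Pi}\big(a\tilde S\sinh\sigma-\tilde aS\sinh s\big),\qquad |B|\lesssim|h|\,w .
\]
In $\partial_s^j(HB)$, the terms with $j+1$ derivatives on $a$ inside $B$ give
\[
\int\Gamma f_j'\,d\sigma-c_{\rm n}f_j',\qquad \Gamma=\Gamma_0\,\frac S{\tilde S},\qquad \Gamma_0=\frac12\chi(s-\sigma)H .
\]
The only other term that could lose a derivative is the one containing $\partial_s^m\Lambda$. In it, we write
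\[
\int_0^1Z^{(m+1)}(s+th)\,dt=\frac{Z^{(m)}(s+h)-Z^{(m)}(s)}h .
\]
In this term $B$ is undifferentiated, so it cancels the factor $1/h$.

Consequently, every remaining term is bounded by $\beta q|h|^{-1/4}$ times
\[
w+|f_m(s)|+|f_m(s+h)|+\int_0^1|f_m(s+th)|\,dt .
\]
Here we used that $m\ge4$, so that at most one factor has order $m$. We also used that $a$ enters $H$ and $S/\rho$ only through $a/\rho^2$, and that $w\lesssim\rho^2$. Minkowski's inequality now gives \eqref{diff}.

To prove \eqref{skew}, integrate by parts in $\sigma$ and symmetrize in $s$ and $\sigma$. Since $\Gamma_0$ is symmetric, the resulting kernel is bounded by
\[
C\Big(|(\partial_s+\partial_\sigma)\Gamma_0|+|s-\sigma|\,|\nabla\Gamma_0|+|\Gamma_0|\Big)\sup_{[s,\sigma]}(\mathcal W+|\mathcal W'|).
\]
By \eqref{H}, the parenthesis is $O(\beta q|s-\sigma|^{-1/4})$. Schur's test finishes the proof.
\end{proof}

\begin{lemma}\label{lem:flux}
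For $s\ge0$, we have $\frac12\big(\psi(Z(-s))-\psi(Z(s))\big)=J(s)+O(\beta qw)$.
\end{lemma}

\begin{proof}
The stream function $\psi_\times$ of $\one_{\{x_1x_2>0\}}$ is odd in each variable and satisfies $\partial_1\partial_2\psi_\times=2G$. Hence $\psi_\times=2\int_0^{x_1}\!\int_0^{x_2}G$. At $x=Z(\pm s)$ this equals $2q\,a(\pm s)(1+O(\beta))$, which gives the main term.

Up to a constant,
\[
\psi_\times-\psi=\int_\Sigma F(x,z)\,dz,\qquad F(x,z)=G(x-z)+G(x+z),
\]
where $\Sigma$ is the signed region between the axes and $Z(\R)$. Slice $\Sigma$ by $z_1-z_2=2\sinh\sigma$. The slice has area $O(\tilde w)\,d\sigma$. We use the same three regions as before, with $x=Z(\pm s)$:
\begin{itemize}
\item For $\vartheta\ge10$, we have $F=2G(z)+O(\beta q\vartheta^{-2})$.
\item For $\vartheta\le\frac1{10}$, we have $F=2G(x)+O(\beta q\vartheta^2)$. Since $|x|^2=4\sinh^2s+2a(\pm s)$, the two values of $G(x)$ differ by $O(\beta qw\rho^{-2})$.
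\item In between, we have $F=2q+O\big(\beta q(1+|\sigma\mp s|^{-1/4})\big)$.
\end{itemize}
In the difference $F(Z(s),z)-F(Z(-s),z)$ the leading terms cancel. Integrating the remainders against $\tilde w\,d\sigma$ gives $O(\beta qw)$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BaCh} H. Bahouri and J.-Y. Chemin, \'Equations de transport relatives \`a des champs de vecteurs non-lipschitziens et m\'ecanique des fluides, \emph{Arch. Ration. Mech. Anal.} 127 (1994).
\bibitem{BC} A. Bertozzi and P. Constantin, Global regularity for vortex patches, \emph{Comm. Math. Phys.} 152 (1993).
\bibitem{BGM} A. Bronzi, R. Guimar\~aes and C. Mondaini, On the locally self-similar blowup for the generalized SQG equation, arXiv preprint (2024).
\bibitem{BSV} T. Buckmaster, S. Shkoller and V. Vicol, Nonuniqueness of weak solutions to the SQG equation, \emph{Comm. Pure Appl. Math.} 72 (2019).
\bibitem{CFMS} \'A. Castro, D. Faraco, F. Mengual and M. Solera, Unstable vortices, sharp non-uniqueness with forcing, and global smooth solutions for the SQG equation, preprint (2025).
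\bibitem{Ch} J.-Y. Chemin, Persistance de structures g\'eom\'etriques dans les fluides incompressibles bidimensionnels, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 26 (1993).
\bibitem{CCG} A. C\'ordoba, D. C\'ordoba and F. Gancedo, Uniqueness for SQG patch solutions, \emph{Trans. Amer. Math. Soc. Ser. B} 5 (2018).
\bibitem{CFMR} D. C\'ordoba, M. Fontelos, A. Mancho and J. Rodrigo, Evidence of singularities for a family of contour dynamics equations, \emph{Proc. Natl. Acad. Sci. USA} 102 (2005).
\bibitem{De} S. Denisov, The sharp corner formation in 2D Euler dynamics of patches: infinite double exponential rate of merging, \emph{Arch. Ration. Mech. Anal.} 215 (2015).
\bibitem{Ga} F. Gancedo, Existence for the $\alpha$-patch model and the QG sharp front in Sobolev spaces, \emph{Adv. Math.} 217 (2008).
\bibitem{GP} F. Gancedo and N. Patel, On the local existence and blow-up for generalized SQG patches, \emph{Ann. PDE} 7 (2021).
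\bibitem{GS} F. Gancedo and R. Strain, Absence of splash singularities for surface quasi-geostrophic sharp fronts and the Muskat problem, \emph{Proc. Natl. Acad. Sci. USA} 111 (2014).
\bibitem{GSP} J. G\'omez-Serrano and M. Pasquariello, Self-similar solutions for the gSQG patch equations, arXiv:2610.32857.
\bibitem{JZ1} J. Jeon and A. Zlato\v s, An improved regularity criterion and absence of splash-like singularities for g-SQG patches, \emph{Anal. PDE} 17 (2024).
\bibitem{JZ2} J. Jeon and A. Zlato\v s, Well-posedness and finite time singularity for touching g-SQG patches on the plane, arXiv:2509.01687.
\bibitem{JS} H. Jia and V. \v Sver\'ak, Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?, \emph{J. Funct. Anal.} 268 (2015).
\bibitem{KRYZ} A. Kiselev, L. Ryzhik, Y. Yao and A. Zlato\v s, Finite time singularity for the modified SQG patch equation, \emph{Ann. of Math.} 184 (2016).
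\bibitem{KS} A. Kiselev and V. \v Sver\'ak, Small scale creation for solutions of the incompressible two-dimensional Euler equation, \emph{Ann. of Math.} 180 (2014).
\bibitem{KYZ} A. Kiselev, Y. Yao and A. Zlato\v s, Local regularity for the modified SQG patch equation, \emph{Comm. Pure Appl. Math.} 70 (2017).
\bibitem{Lu} X. Luo, Eulerian uniqueness of the $\alpha$-SQG patch problem, arXiv:2403.04219.
\bibitem{MS} F. Mengual and M. Solera, Sharp nonuniqueness for the forced 2D Navier--Stokes and dissipative SQG equations, arXiv:2601.00331.
\bibitem{Ro} J. Rodrigo, On the evolution of sharp fronts for the quasi-geostrophic equation, \emph{Comm. Pure Appl. Math.} 58 (2005).
\bibitem{SD} R. Scott and D. Dritschel, Scale-invariant singularity of the surface quasigeostrophic patch, \emph{J. Fluid Mech.} 863 (2019).
\bibitem{Vi} M. Vishik, Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II, arXiv preprints (2018).
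\bibitem{Yu} V. Yudovich, Non-stationary flows of an ideal incompressible fluid, \emph{Zh. Vychisl. Mat. Mat. Fiz.} 3 (1963).
\end{thebibliography}

\end{document}
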